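# Non-trivial Floyd boundary does not imply relative hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Olshanskii, Osin and Sapir asked whether every finitely generated group with non-trivial Floyd boundary is relatively hyperbolic. We show that the answer is no, whichever Floyd function is used. For the classical polynomial Floyd functions we give a finitely presented counterexample. We also construct a thick group with a non-elementary convergence action. This settles both questions in Levcovitz's paper *Thick groups have trivial Floyd boundary*.

## 1. Introduction

A *Floyd function* is a non-increasing summable function $f:\mathbb N\to(0,\infty)$ with $f(n)/f(n+1)$ bounded. Let $G$ be a group with a finite generating set $S$. Give each edge $e$ of the Cayley graph the length $f(d(1,e))$. The metric completion is compact, and the added points form the *Floyd boundary* $\partial_f(G,S)$ [F]. It is *non-trivial* if it has at least three points. Throughout, "relatively hyperbolic" means hyperbolic relative to proper subgroups.

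For finitely generated groups that are not virtually cyclic,

$$\text{relatively hyperbolic}\ \Rightarrow\ \text{non-trivial Floyd boundary}\ \Rightarrow\ \text{non-elementary convergence action}.$$

The first implication is Gerasimov's theorem [G], which holds with $f(n)=\lambda^n$ for some $\lambda<1$. The second is due to Karlsson [K].

Olshanskii, Osin and Sapir asked whether the first implication can be reversed [OOS, Problem 7.11]. This is also Conjecture A of [Y] and Question 1 of [L]. To my knowledge, the best previous results are the following.

- If the Floyd boundary is non-trivial, all asymptotic cones have cut points [OOS, Proposition 4.28].
- Thick groups, which are not relatively hyperbolic [BDM], have one-point Floyd boundary (Levcovitz [L]).
- Dunwoody's inaccessible group does not act geometrically finitely on its Floyd boundary (Yang [Y]). That group is, however, relatively hyperbolic.
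- Das and Mj [DM] disproved a variant of the conjecture in which Floyd distance is measured only along quasi-geodesics. Their group has trivial Floyd boundary.

Levcovitz also asked whether a thick group can have a non-trivial convergence action [L, Question 2]. We answer both questions.

**Theorem A.** *There is a finitely generated group $G$, not relatively hyperbolic, such that:*

1. *for every finite generating set $S$ there is $\lambda<1$ such that $\partial_f(G,S)$ is uncountable whenever $\inf_n f(n)/\lambda^n>0$;*
2. *for every Floyd function $f$ there is a finite generating set $S$ such that $\partial_f(G,S)$ is uncountable.*

**Theorem B.** *There is a finitely presented group $G$, not relatively hyperbolic, such that $\partial_f(G,S)$ is uncountable for every finite generating set $S$ and every Floyd function with $\inf_n f(n)\exp(n^{1/4})>0$. This includes $f(n)=(1+n)^{-p}$ for all $p>1$.*

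**Theorem C.** *There is a finitely generated torsion-free group that is thick of order at most $1$ and has a non-elementary convergence action.*

By Levcovitz's theorem, every Floyd boundary of the group in Theorem C is a point. Thus neither implication above can be reversed. Theorem B also answers, with a finitely presented example, the question in [MOY, Remark 2.2] of whether a non-elementary convergence group can fail to be relatively hyperbolic.

The groups in Theorems A and B have torsion. We do not decide whether a finitely presented counterexample exists for exponential Floyd functions.

**Method.** We glue finite blocks to obtain a set $\Omega$ with a transitive action of a countable group $W$. We then build a function on $\Omega$ whose oscillation decays from block to block. Finally, we enlarge a point stabiliser to a finitely generated group in which prescribed elements are short. The Floyd estimate requires only *upper* bounds on word length.

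Amalgamating a ray of finite groups with a finitely generated group is an idea of Dunwoody [Du]. Amalgams over infinitely generated subgroups were applied to this problem in [DM]. The branched covers in Section 4 are inspired by Brady [Bra], and the distant bypasses in Section 5 by Baker and Riley [BR].

The letters $C,c$ denote positive constants that may change from line to line. The *jump* of a function on a pair or an edge is the absolute difference of its two values.

## 2. Three lemmas

The first lemma is a quantitative form of the Higman–Neumann–Neumann embedding; compare [Ol].

**Lemma 1.** *Let $A$ be a countable group and let $a_1,a_2,\ldots\in A$. Then $A$ embeds in a finitely generated group $R$, containing an element of infinite order, such that $|a_i|_R=O(\log(i+1))$. If $A$ is torsion-free, $R$ can be chosen torsion-free. If $A$ is recursively presented and the $a_i$ are given by a computable sequence of words, $R$ can be chosen finitely presented.*

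*Proof.* After interleaving with a generating sequence, we may assume that the $a_i$ generate $A$. Let $u_i$ be the $i$-th positive word in $x,y$, listed by length, and put $w_i=u_izu_i^{-1}\in F=F(x,y,z)$. The $w_i$ freely generate a free group. So do the elements $a_iw_i\in A*F$, as the retraction onto $F$ shows. Form the HNN extension

$$R=\langle A*F,\ t\mid tw_it^{-1}=a_iw_i\ \ (i\ge1)\rangle .$$

It is generated by $x,y,z,t$, and $|a_i|\le 2|w_i|+2$. It is torsion-free if $A$ is. In the recursive case it is recursively presented, so it embeds in a finitely presented group by Higman's theorem [H]. An inclusion of finitely generated groups is Lipschitz, so the bound persists. ∎

For the rest of this section, a countable group $W$ acts transitively on a set $\Omega$, and $P$ is the stabiliser of a point $o$. We assume that $W=\langle P,S_0\rangle$ for a finite set $S_0$. Equivalently, the graph on $\Omega$ with edges $\{wo,wso\}$, for $w\in W$ and $s\in S_0$, is connected.

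Let $\hat P\supseteq P$ be an infinite finitely generated group, and put

$$G=W*_P\hat P .$$

Write $|\cdot|$ for word length in $G$ with respect to $S_0$ and a finite generating set of $\hat P$.

**Lemma 2.** *Let $\psi:\Omega\to[0,1]$ have dense image. Suppose that, for a non-increasing function $h$,*

$$|\psi(wo)-\psi(wso)|\le h(|w|)\qquad(w\in W,\ s\in S_0).$$

*Then there is a function $\Psi:G\to[0,1]$, equal to $\psi(wo)$ on $w\hat P$ for each $w\in W$, such that*

$$|\Psi(g)-\Psi(gx)|\le |x|\,h\big(\max(0,|g|-|x|)\big)\qquad(g,x\in G).\tag{1}$$

*If $\Psi$ is Lipschitz for some Floyd metric on $G$, the corresponding Floyd boundary maps continuously onto $[0,1]$.*

*Proof.* In the Bass–Serre tree of $G$, the neighbours of the vertex $W$ are the cosets $w\hat P$ with $w\in W$. They correspond bijectively to the points $wo\in\Omega$. Put $\Psi(g)=\psi(wo)$, where $w\hat P$ is the neighbour of $W$ on the geodesic from $W$ to $g\hat P$.

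Then $\Psi$ is constant on left cosets of $\hat P$. If $s\in S_0$ and $g\notin W$, the vertices $g\hat P$ and $gs\hat P$ are both adjacent to $gW\ne W$, so $\Psi(g)=\Psi(gs)$. If $g\in W$, the hypothesis applies. Summing along a geodesic from $g$ to $gx$ gives (1).

A Floyd-Lipschitz function extends continuously to the completion. The infinite set $w\hat P$ accumulates at a boundary point, where the extension equals $\psi(wo)$. So the image of the boundary is compact and dense in $[0,1]$. ∎

**Lemma 3.** *Suppose that $\hat P=R\times\mathbb Z$, where $R$ has an element of infinite order. Suppose also that, for every $m$, any two points of $\Omega$ are joined by a finite chain in which consecutive points have a common stabiliser of order at least $m$. Then $G$ is not relatively hyperbolic.*

*Proof.* Suppose it is. By [Bo], $G$ acts on a connected hyperbolic graph with finite edge stabilisers and finitely many edge orbits. The infinite vertex stabilisers are the conjugates of the peripheral subgroups. The graph is *fine*: each edge lies in finitely many circuits of each length.

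We recall why the common stabiliser of two distinct vertices $u,v$ has uniformly bounded order. Geodesics from $u$ to $v$ stay within a uniform distance $D$ of each other at equal times. Take two with different first edges. Follow them to $v$, or for time $D+1$ if that comes first, and join them by a geodesic, which avoids $u$. This shows that their first edges lie on a circuit of length at most $3D+2$. So the number of first edges is uniformly bounded. The stabiliser permutes these edges, and the bound follows.

A generator of the central factor $\mathbb Z$ has a centraliser containing $\mathbb Z^2$. It is therefore conjugate into a peripheral subgroup [Os], so it fixes a vertex $v$. This vertex is unique by the previous paragraph. Hence $\hat P$ fixes $v$.

The map $wo\mapsto wv$ is thus well defined and $W$-equivariant. It identifies any two points whose common stabiliser is large enough, so by hypothesis it is constant. Hence $W$ fixes $v$, and so does $G$. This contradicts the properness of the peripheral subgroups. ∎

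## 3. Proof of Theorem A

### 3.1. A tree of finite blocks

Put $M_n=2^{3^n}$ for $n\ge0$. For $n\ge1$ let

$$Z_n=\mathbb Z/2M_n,\qquad K_n=Z_1\times\dots\times Z_{n-1},\qquad Q_n=K_n\times Z_n\times Z_n .$$

The group $Q_n$ acts on the *block* $B_n=\{x_i^n,\,y_i^n: i\in Z_n\}$ by

$$(k,a,b)\,x^n_i=x^n_{i+a},\qquad (k,a,b)\,y^n_i=y^n_{i+b}.$$

We view $B_n$ as two polygons, with *sides* $(x^n_i,x^n_{i+1})$ and $(y^n_i,y^n_{i+1})$. Let $Q_0=1$, and let $B_0=\{b_0,b_1,b_2\}$ be a triangle.

Form a graph of groups with vertex groups $Q_0,Q_1,\ldots$. Join vertex $0$ to vertex $1$ by three edges $\alpha_0,\beta_0,\beta_0'$ with trivial groups. For $n\ge1$, join $n$ to $n+1$ by two edges $\alpha_n,\beta_n$, each with group $K_{n+1}=K_n\times Z_n$. This group is included in $Q_{n+1}$ as the first factor. It is included in $Q_n$ as $K_n\times0\times Z_n$ for $\alpha_n$, and as $K_n\times Z_n\times 0$ for $\beta_n$.

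To each edge we assign two ordered pairs, both fixed pointwise by the edge group:

| edge | pair in the lower block | pair in the upper block |
|---|---|---|
| $\alpha_0$ | $(b_0,b_1)$ | $(x^1_0,y^1_0)$ |
| $\beta_0$ | $(b_0,b_2)$ | $(y^1_0,y^1_{M_1})$ |
| $\beta'_0$ | $(b_1,b_2)$ | $(y^1_0,y^1_{M_1})$ |
| $\alpha_n$ | $(x^n_0,x^n_1)$ | $(x^{n+1}_0,y^{n+1}_0)$ |
| $\beta_n$ | $(y^n_0,y^n_1)$ | $(y^{n+1}_0,y^{n+1}_{M_{n+1}})$ |

Let $W$ be the fundamental group, taken with respect to the maximal tree formed by the $\alpha_n$. Let $T$ be its Bass–Serre tree. Choose stable letters $t_n$ so that a lift of $\beta_n$ joins the vertices $Q_n$ and $t_nQ_{n+1}$, and choose $t_0'$ likewise.

Each vertex $wQ_n$ of $T$ carries a block $wB_n\subset W\times_{Q_n}B_n$, said to have *level* $n$. Along every edge of $T$, identify the corresponding translates of the two pairs in the table. Let $\Omega$ be the resulting $W$-set. A function on $\Omega$ is the same as a family of functions on the blocks that agree along the edges of $T$.

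Each edge group is the full stabiliser in $Q_n$ of its pair in the lower block. Hence:

> $(*)$ The edges of $T$ leading up from a block correspond bijectively to the sides of that block.

### 3.2. Word lengths

Put $o=b_0$, $P=\operatorname{Stab}_W(o)$, $a_0=t_0^{-1}$, and $a_n=(0,1,0)\in Q_n$ for $n\ge1$. The table gives, for $n\ge1$,

$$x^n_0=o,\qquad y^n_0=a_{n-1}o,\qquad t_ny_0^{n+1}=y_0^n,\qquad t_0'y_0^1=y_0^1=b_1.$$

Also $b_2=t_0y^1_{M_1}$. So $W$ is transitive on $\Omega$, and

$$\begin{gathered}K_n\times0\times Z_n\subset P,\qquad 0\times Z_n\times0\subset a_{n-1}Pa_{n-1}^{-1},\\ t_n\in a_{n-1}Pa_n^{-1},\qquad t_0'\in a_0Pa_0^{-1}.\end{gathered}\tag{2}$$

By induction, $W=\langle P,a_0\rangle$.

List the elements of $P$ used in (2), in order of $n$. At most $2^{C3^n}$ are used up to stage $n$. By Lemma 1, embed $P$ in a group $R$ in which those used at stage $n$ have length $O(3^n)$. Define

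$$G=W*_P(R\times\mathbb Z),\qquad S_0=\{a_0\}.$$

By (2), $|a_n|\le2|a_{n-1}|+C3^n$, so $|a_n|=O(3^n)$. Applying (2) again gives

$$|g|\le C3^n\qquad\text{for all }g\in Q_n\cup\{t_n\}.\tag{3}$$

### 3.3. The group is not relatively hyperbolic

Call a pair glued along a lift of $\beta_n$ an *$n$-link*; for $n=0$ include the lifts of $\beta_0'$. An $n$-link is fixed pointwise by a conjugate of $K_{n+1}$. It is a pair of opposite vertices of a $y$-polygon of level $n+1$. By $(*)$, its two points are therefore joined by a chain of $(n+1)$-links.

The points $o=b_0$ and $a_0o=b_1$ are joined by two $0$-links. It follows that, for every $n$, the $n$-links connect $\Omega$. Since $|K_n|\to\infty$, Lemma 3 applies.

### 3.4. The function

Root $T$ at $Q_0$ and put $\psi(b_0)=0$, $\psi(b_1)=1$, $\psi(b_2)=\frac12$. We extend $\psi$ outwards, one block at a time. On entering a block of level $n$, the values on one pair are prescribed. There are three cases.

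- *The pair is a side.* Interpolate linearly the other way round its polygon. If there is a second polygon, give all its vertices one of the two prescribed values.
- *The pair is $(x_i,y_j)$.* Make $\psi$ constant on each polygon.
- *The pair is $(y_j,y_{j+M_n})$.* Interpolate linearly along both halves of the $y$-polygon. Give all vertices of the $x$-polygon one of the two prescribed values.

Let $\tau$ be the jump on the entry pair. In each case the oscillation of $\psi$ on the block is $\tau$, and every side other than the entry pair has jump at most $\tau/M_n$.

So oscillation never increases along a path moving away from the root. By $(*)$, each step from level $n$ up to level $n+1$ divides it by at least $M_n$, except possibly the first step. In particular, the chains of $n$-links from $b_0$ to $b_1$ constructed in §3.3 have jumps at most $1/M_n$. Hence $\psi$ has dense image.

Let $1\neq w\in W$, and consider the geodesic in $T$ from $Q_0$ to $wQ_0$. Suppose it has $u_n$ steps from level $n$ to level $n+1$, and put $\Lambda=\sum_n u_n3^n$. Both $wo$ and $wa_0o$ lie in $wB_0$, so

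$$|\psi(wo)-\psi(wa_0o)|\le2\prod_n M_n^{-u_n}=2^{1-\Lambda}.$$

The geodesic returns to level $0$, so it also has exactly $u_n$ steps from level $n+1$ to level $n$. It expresses $w$ as a product with one vertex-group element, and at most one stable letter or its inverse, for each step. By (3), $|w|\le C\Lambda$.

Thus Lemma 2 applies with $h(r)=2\mu^r$ for some $\mu<1$.

For any finite generating set $S$ we have $|g|\ge c|g|_S$. By (1), $\Psi$ is Lipschitz for the Floyd function $\lambda^n$ with $\lambda=\mu^c$. This proves (1) of Theorem A.

Every Floyd function satisfies $f(n)\ge c\mu^{rn}$ for some integer $r\ge1$. Take $S=\{x:|x|\le r\}$. Then $|g|\ge r(|g|_S-1)$, and inequality (1) shows that $\Psi$ is Lipschitz for the Floyd metric given by $f$ and $S$. This proves (2) of Theorem A. ∎

## 4. Proof of Theorem B

To obtain a finite presentation we add three-dimensional blocks, which make the relations of high level follow from those of lower level. The tree $T$ is replaced by a CAT(0) square complex. Put $N=300$.

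### 4.1. Models

In the following cell complexes, every edge has an orientation and a *level* in $\{0,1,2,\dots\}$. The level $n(\sigma)$ of a cell is the largest level of its edges.

**Edge models.** There is one edge $E_n$ of each level $n$.

**Face models.** Take one triangle for every choice of orientations and of levels differing pairwise by at most $1$. For each $n\ge N$ take also a quadrilateral $D_n$. It has one *short* side of level $n$. Its other three sides have level $\lfloor n/2\rfloor$ and form a directed path with the same initial and terminal vertices, called the *detour*.

**Polyhedron models.** Let $\Sigma$ be the triangulated sphere with vertices $v,v',r_i,r_i'$ ($i\in\mathbb Z/12$) and triangles

$$v\,r_ir_{i+1},\qquad r_ir_{i+1}r_i',\qquad r_{i+1}r_i'r'_{i+1},\qquad v'r'_ir'_{i+1}.$$

For $j=2,3$, divide the twelve edges at $v$ into $j$ equal groups of consecutive edges. Replace $v$ by a $(j-1)$-simplex $\Delta$, attaching one group to each of its vertices. This gives a cellulated sphere $\Sigma_j$ with $j$ quadrilaterals, all other faces being triangles. Collapsing $\Delta$ gives back $\Sigma$. Call the edges of $\Delta$ *short* and the others *long*.

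The polyhedron models are the following $3$-balls:

- for each triangle model with all levels at least $N$, one ball bounded by $\Sigma_3$, with $\Delta$ labelled as that triangle;
- for each $n\ge N$, two balls bounded by $\Sigma_2$, with $\Delta$ labelled as $E_n$.

In each ball, label every quadrilateral as the model $D_m$ determined by its short side. This is consistent because no two quadrilaterals share a long edge. Give the remaining edges level $\lfloor n(\Delta)/2\rfloor$ and any orientation. Every face is then isomorphic to a face model, and we fix an isomorphism.

### 4.2. The square complex

Define a connected square complex $\bar X$ with one vertex for each model. Each side of a face model gives an edge joining that face model to an edge model. Each face of a polyhedron model gives an edge joining that polyhedron model to a face model. Each edge $e$ of a polyhedron model $\Pi$, lying in faces $\sigma$ and $\sigma'$, gives a square with corners $\Pi,\sigma,e,\sigma'$.

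The vertex links are as follows.

- At a face model the link is a complete bipartite graph, possibly with one part empty.
- At a polyhedron model it is the dual graph of $\Sigma_j$. This has girth at least $4$, since two faces share at most one edge and no three faces are pairwise adjacent.
- At $E_n$ it is a graph $L_n$ whose size is bounded independently of $n$. For $n\ge N$, the two $\Sigma_2$-models of level $n$ give two loops at the vertex of $L_n$ representing the short side of $D_n$. Call this bouquet $L_n^-$.

We next find finite groups $K_n$ with $n+1\le|K_n|\le C(n+1)$, and regular $K_n$-covers $\tilde L_n\to L_n$, such that

$$\tilde L_n\text{ has girth at least }5,\quad\text{and the preimage of }L_n^-\text{ is connected for }n\ge N.\tag{4}$$

Orient the edges of $L_n$ and label them injectively by letters $z_1,\dots,z_r$, where $r$ is independent of $n$. For $n\ge N$, use $z_1,z_2$ for the loops of $L_n^-$. Sending $z_3,\dots,z_r$ to long small-cancellation words gives a retraction $F(z_1,\dots,z_r)\to F(z_1,z_2)$ that kills no non-trivial element of length at most $4$. By residual finiteness, there is a finite quotient $K$ of $F(z_1,z_2)$ in which these elements still survive.

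Let $K_n$ be the image of $F(z_1,z_2)$ in $K\times\mathbb Z/(n+1)$, where both generators map to $1$ in the second factor. The labels define a $K_n$-cover of $L_n$. It has girth at least $5$ by the choice of $K$, and $L_n^-$ has connected preimage because $z_1,z_2$ generate $K_n$.

Make $\bar X$ a complex of groups with group $K_n$ at $E_n$ and trivial groups elsewhere. Use the labels as twisting elements, so that the local development at $E_n$ has link $\tilde L_n$. Give each square the metric of the symmetric hyperbolic quadrilateral with angle $2\pi/5$ at the edge-model corner and three right angles. Every circuit in a developed link then has length at least $2\pi$.

By the developability theorem for non-positively curved complexes of groups [BH, III.$\mathcal C$.4.17], the fundamental group $W$ acts on a CAT($-1$) square complex $X$ with these links and with quotient $\bar X$. A vertex over $E_n$ has stabiliser isomorphic to $K_n$, and the other vertex stabilisers are trivial. The $1$-skeleton of $X$ is Gromov hyperbolic. With Euclidean unit squares, $X$ is also CAT(0).

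For each vertex of $X$ take a copy of its model, and glue these copies as prescribed by the edges of $X$. The result is a connected $3$-complex $\mathcal K$ with an action of $W$. Its cells of positive dimension are the vertices of $X$, and the stabiliser of a cell fixes it pointwise.

From now on, "edge" and "vertex" refer to $\mathcal K$. Two cells are *neighbours* if they are adjacent in $X$.

Let $\Omega$ be the vertex set of $\mathcal K$. The triangle models identify all endpoints of all the $E_n$ in $\mathcal K/W$, so $W$ is transitive on $\Omega$. Fix $o\in\Omega$, with stabiliser $P$. Choose lifts $\tilde E_n$ starting at $o$, and elements $s_n\in W$ such that $\tilde E_n$ ends at $s_no$. Put $S_0=\{s_0,\dots,s_N\}$.

### 4.3. A finite relative presentation

**Proposition 4.** *The group $W$ is the quotient of $P*F(S_0)$ by finitely many relators.*

*Proof.* We first check that $\mathcal K$ is simply connected. Given a covering of $\mathcal K$, assign to each cell the set of lifts of its characteristic map. Restriction gives bijections along the edges of $X$, and these commute around squares. Since $X$ is simply connected, there is a compatible choice of lifts. This is a section of the covering.

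Let $\mathcal K_n$ consist of $\Omega$ and all edges and faces of level at most $n$. We claim that $\mathcal K_n$ retracts onto $\mathcal K_{n-1}$ for $n>N$.

Map each edge $e$ of level $n$ to the detour of some quadrilateral with short side $e$. By (4), any two such quadrilaterals are connected by a chain of $\Sigma_2$-polyhedra with $\Delta=e$. In each of these, the faces other than the two quadrilaterals form a disc in $\mathcal K_{n-1}$. So all detours of $e$ are homotopic in $\mathcal K_{n-1}$ relative to their endpoints. The map therefore extends over the quadrilaterals of level $n$.

A triangle of level $n$ is the face $\Delta$ of a $\Sigma_3$-polyhedron. There the three detours of its sides bound a disc in $\mathcal K_{n-1}$. The image of each side is homotopic in $\mathcal K_{n-1}$ to the corresponding detour. For sides of level $n$ this was just shown, and for sides of level $n-1$ the quadrilateral itself lies in $\mathcal K_{n-1}$. So the map extends over the triangle, proving the claim.

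The union of the $\mathcal K_n$ is the $2$-skeleton of $\mathcal K$. Hence $\mathcal K_N$ is connected and simply connected. On it, $W$ acts without inversions, with one vertex orbit, finite edge stabilisers, and finitely many orbits of edges and faces. By Brown's theorem [Bro], $W$ is obtained from $P$ by HNN extensions over finite groups, with stable letters $S_0$, followed by one relator for each orbit of faces. ∎

### 4.4. The function

Let $d(\sigma)$ be the distance in the $1$-skeleton of $X$ from $\tilde E_0$ to the cell $\sigma$. Put $q=0.99$ and give each edge the *weight*

$$\omega(e)=q^{\,n(e)+d(e)}.$$

**Lemma 5.** *Let $A$ be a side of a face $\sigma$, or a face or the union of two adjacent faces of a polyhedron $\sigma$. In the model of $\sigma$, every edge path between vertices of $A$ can be replaced by a path in $A$ with the same endpoints and no greater weight.*

*Proof.* The values of $d$ on the edges of $\sigma$ differ by at most $4$. We have $q^5>0.9$ and $q^{N/2-5}<\frac14$. So after rescaling, the short edges of $\sigma$ have weight at most $\frac14$, and its other edges have weight in $[0.9,1]$. (If $\sigma$ is a triangle, none of its edges counts as short.) The ratio of any two short weights is at least $0.9$. The case of a face is now immediate.

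Let $\sigma$ be a polyhedron. It suffices to treat a non-trivial simple path $\gamma$ with no edge in $A$. The set $A\cap\Delta$ is empty or a simplex. If $\gamma$ has only short edges, its endpoints therefore span a short edge of $A$. Then $\gamma$ has two edges and is heavier than that edge.

Otherwise, collapse $\Delta$. The image $\bar A\subset\Sigma$ is the vertex $v$, one triangle, two adjacent triangles, or two opposite triangles at $v$. In each case, inspection of $\Sigma$ shows that $\bar A$ has diameter at most $2$ and contains every shortest edge path between its vertices.

Let $j\le2$ be the distance between the images of the endpoints of $\gamma$. The image of $\gamma$ is non-trivial and has no edge in $\bar A$, so $\gamma$ has at least $j+1$ long edges. A shortest path in $\bar A$ lifts to a path in $A$ with the required endpoints, having $j$ long edges and at most one short edge. Finally, $j+\frac14\le0.9(j+1)$. ∎

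Call a neighbour of $\sigma$ *earlier* if it has smaller $d$. Since $X$ is a CAT(0) square complex, every cell $\sigma\ne\tilde E_0$ has one or two earlier neighbours. If it has two, they span a square whose fourth corner is earlier than both [Ch].

By induction on $d$, we define functions $\psi_\sigma$ on the vertices of the model of each cell $\sigma$, such that:

- (i) the functions of neighbouring cells agree;
- (ii) the jump on each edge $e$ is at most $\omega(e)$;
- (iii) for $\sigma\ne\tilde E_0$, the values on $\sigma$ lie in the convex hull of the values on its earlier neighbours.

Start with the values $0$ and $1$ on $\tilde E_0$. For any other $\sigma$, the functions of its earlier neighbours agree on their overlap, because of the square just mentioned. If an earlier neighbour contains $\sigma$, restrict its function.

Otherwise the earlier neighbours form a subcomplex $A$ as in Lemma 5. By that lemma, the given function on $A$ is $1$-Lipschitz for the weighted path metric of $\sigma$. Extend it to a $1$-Lipschitz function by McShane's formula, and truncate to the convex hull of its values on $A$. This completes the induction.

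We obtain $\psi:\Omega\to[0,1]$. Each edge of level $n$ lies in a triangle whose other two sides have level $n+1$. So the endpoints of $\tilde E_0$ are joined by a path of edges of any prescribed level, and $\psi$ has dense image by (ii).

**Lemma 6.** *Suppose that a geodesic in the $1$-skeleton of $X$ from $\tilde E_0$ to an edge $e$ has length $m$, and that the largest level of a cell on it is $k$. Then the jump of $\psi$ on $e$ is at most $C\exp(-c(m+k))$.*

*Proof.* By (ii), the jump is at most $q^m$.

Let $\sigma$ be a cell of level $k$ on the geodesic. Consider all cells $\sigma'$ with $d(\sigma')=d(\sigma)$ that lie on geodesics from $\tilde E_0$ to $e$. By repeated use of (iii), the values on $e$ lie in the convex hull of the values on these cells. By hyperbolicity, these cells lie in a ball of uniformly bounded radius about $\sigma$.

For neighbouring cells, the numbers $n(\cdot)+2$ differ by a factor of at most $2$. So any two vertices of cells in this ball are joined by a path of boundedly many edges, each of level at least $ck-2$. By (ii), the jump on $e$ is at most $Cq^{ck}$. Take the geometric mean of the two bounds. ∎

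### 4.5. The group

For every model $\tau$ choose a lift $\tilde\tau$ containing $o$, keeping the lifts $\tilde E_n$ already chosen. Write each neighbour of $\tilde\tau$ as $g\tilde\tau'$, and call $g$ a *transition* of level $n(\tau)$. There are $O(n+1)$ transitions of level $n$.

An edge path from $o$ to $go$ with levels $j_1,\dots,j_r$ gives a factorisation

$$g\in Ps_{j_1}^{\pm1}P\cdots Ps_{j_r}^{\pm1}P.$$

Fix such a factorisation for each $s_n$ with $n>N$, using a detour. Fix one also for each transition of level $n$, using a path in the larger of the two neighbouring cells. For these, $r$ is bounded and all $j_i\le2n+2$.

List the elements of $P$ that occur, in order of $n$. There are $O((n+1)^2)$ of them up to stage $n$.

All of this can be done effectively. The complex of groups is computable, so $W$ is recursively presented, and equality and incidence of cells and vertices of $\mathcal K$ are recursively enumerable. Hence $P$ is a recursively enumerable subgroup of $W$, so it is recursively presented. Each choice above can be made by exhaustive search.

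By Lemma 1, $P$ embeds in a finitely presented group $R$ in which the elements listed at stage $n$ have length $O(\log(n+2))$. Define

$$G=W*_P(R\times\mathbb Z).$$

**Finite presentation.** By Proposition 4, $G$ is the quotient of $(R\times\mathbb Z)*F(S_0)$ by finitely many relators.

**Failure of relative hyperbolicity.** The graph underlying $\mathcal K_N$ is connected. Subdividing its edges by triangles as in §3.3 and §4.4, we see that the edges of level $n$ connect $\Omega$ for every $n\ge N$. Each is fixed pointwise by a group of order at least $n+1$. Lemma 3 applies.

**The Floyd boundary.** For $n>N$ we have $|s_n|\le3|s_{\lfloor n/2\rfloor}|+C\log n$. So $|s_n|=O((n+1)^2)$, and transitions of level $n$ have length $O((n+1)^2)$.

Let $w\in W$ and $j\le N$, and let $m,k$ be as in Lemma 6 for the edge $w\tilde E_j$. Following the geodesic expresses $w$ as a product of $m$ transitions of level at most $k$ and an element of the finite group $\operatorname{Stab}(\tilde E_j)$. Hence $|w|\le C(m+k+1)^3$, and Lemma 6 gives

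$$|\psi(wo)-\psi(ws_jo)|\le C\exp(-c|w|^{1/3}).$$

Apply Lemma 2. By (1), $\Psi$ is Floyd-Lipschitz for every finite generating set and every $f$ with $\inf_n f(n)\exp(n^{1/4})>0$. This proves Theorem B. ∎

## 5. Proof of Theorem C

We use the definitions of [L]. A space is *wide* if it satisfies the following two conditions.

- Every point is uniformly close to a bi-infinite quasi-geodesic with uniform constants.
- It has linear divergence: any points $a,b$ can be joined by a path of length at most $Cd(a,b)+C$ that avoids the ball of radius $c\,d(z,\{a,b\})-C$ about any prescribed point $z$.

A space is *thick of order at most $1$* if it is coarsely covered by a family of uniformly wide subspaces with the following property. Any two members are connected by a finite chain of members, each of which meets a uniform neighbourhood of the next in an unbounded set.

### 5.1. A wide planar set

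Use the sup-norm on $\mathbb R^2$. We define *patterns* and *gates* recursively. A $0$-gate is a unit square.

The pattern $\Gamma(k,J)$ is a square divided into cells of side $5^k$, with rows and columns numbered $0,\dots,2J$. The even rows are solid. In each odd row, the cells in even columns are $k$-gates, and the cells in odd columns are *holes*, whose interiors are removed. For $k\ge1$, a $k$-gate is a copy of $\Gamma(k-1,2)$.

The $k$-th *bridge* is $B_k=\Gamma(k,2^k)$. Its side is $\ell_k=(2^{k+1}+1)5^k$. Let $H_k$ be a square hole of side $\ell_k$. Place

$$B_0,\ H_1,\ B_1,\ H_2,\ B_2,\ \dots$$

side by side, starting at the origin, with their bottom sides on the positive horizontal axis. Regard the open left half-plane as a hole of infinite side. Let $Y$ be the plane with the interiors of all holes removed.

Thus $Y$ consists of a *lower region* and an *upper region*, joined only by the bridges. It is a union of unit squares.

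A hole in a pattern is surrounded by eight cells of its own size, which contain only smaller holes. Also $\ell_{k+1}\le10\ell_k$. Hence

$$\text{the distance between two holes is at least }\tfrac1{10}\text{ of the smaller side.}\tag{5}$$

**Lemma 7.** *The set $Y$ is wide, and its path metric is at most twice the metric of the plane.*

*Proof.* A planar path with endpoints in $Y$ can be *pushed* into $Y$, by replacing each passage through a hole with the shorter boundary arc. This at most doubles its length, which proves the second assertion.

Push the vertical line through a point of $Y$. We check that the result is a uniform quasi-geodesic. Let $a,b$ lie on it, at distances $h_a,h_b$ from the line. If they lie on the same boundary arc, the length between them is at most $2|a-b|$. Otherwise it is at most $C(|a-b|+h_a+h_b)$. By (5), $\min(h_a,h_b)\le10|a-b|$, and so $\max(h_a,h_b)\le11|a-b|$.

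For divergence, let $r=d(z,\{a,b\})$, and join $a$ to $b$ by a path $\gamma$ in $Y$ of length at most $2|a-b|$. We will avoid the ball $B$ of radius $r/200$ about $z$. We may assume that $\gamma$ meets $B$, so that $r\le2|a-b|$.

Let $\Theta$ be the boundary of the square of radius $r/2$ about $z$. By (5), at most one hole has closure meeting both $B$ and $\Theta$. Removing an open axis-parallel square or half-plane from $\Theta$ leaves a connected set. So the first and last points of $\gamma$ on $\Theta$ are joined by an arc of $\Theta$ missing that hole. Substitute this arc into $\gamma$ and push it into $Y$. The new path avoids $B$ and has length at most $2|a-b|+8r\le18|a-b|$. ∎

### 5.2. The group

Take oriented edge models $E_{k,j}$ of level $k$, for $k\ge0$ and $1\le j\le2^k$. Each of the following triangle models has a *base* and two *legs*. The legs form a directed path from the initial to the terminal vertex of the base.

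- $U_{k,j}$ has base $E_{k,j}$ and legs $E_{k+1,2j-1}$, $E_{k+1,2j}$.
- $V_{k,j,i}$, for $k\ge1$ and $0\le i\le2^k$, has base $E_{k,j}$ and both legs of type $E_{k-1,1}$.

As in §4.2, form the incidence graph $\bar X$ of the models. There are now no squares and no local groups. Its fundamental group $W$ is free, and its universal cover $X$ is a tree.

Gluing models along $X$ gives a complex on whose vertex set $\Omega$ the group $W$ acts transitively. Fix $o\in\Omega$, with stabiliser $P$. For each edge model $E$ choose a lift $\tilde E$ from $o$ to $s_Eo$, where $s_E\in W$. Put $e_0=\tilde E_{0,1}$ and $s=s_{E_{0,1}}$. The $V$-triangles show that the edges of level $0$ connect $\Omega$, so $W=\langle P,s\rangle$.

Every edge is uniquely of the form $e=w\tilde E$. Put $e^-=w$ and $e^+=ws_E$, so that $e$ runs from $e^-o$ to $e^+o$. At a corner of a triangle, two of these elements represent the same vertex. They therefore differ by right multiplication by an element of $P$, which depends only on the corner of the model. Call it a *corner element*.

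The triangle models having an edge of level at most $k$ give $O(4^k)$ corner elements. By Lemma 1, embed $P$ in a finitely generated torsion-free group $R$ in which these have length $O(k+1)$.

Next we assign a position $\operatorname{pos}(e)\in\mathbb Z^2$ to every edge. Let $z_{k,j}$ be the lower-left corner of the $j$-th odd row of $B_k$. Put $\operatorname{pos}(e_0)=z_{0,1}$, and impose the following rules.

- In a triangle of type $U_{k,j}$ with base $e$, the leg of type $E_{k+1,j'}$ has position $\operatorname{pos}(e)+z_{k+1,j'}-z_{k,j}$.
- In a triangle of type $V_{k,j,i}$ with base $e$, the $l$-th leg ($l=1,2$) has position $\operatorname{pos}(e)+(2i\,5^k,\ (2l-1)5^{k-1})$.

Since $X$ is a tree, these rules determine $\operatorname{pos}$ uniquely. They are $W$-invariant, so $\operatorname{pos}(we)=\chi(w)+\operatorname{pos}(e)$ for a homomorphism $\chi:W\to\mathbb Z^2$.

Embed $P$ in $\hat P=R\times\mathbb Z^2$ by $p\mapsto(p,\chi(p))$, and define

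$$G=W*_P\hat P.$$

This group is finitely generated and torsion-free. The homomorphism $\chi$ extends to $G$, using the projection $\hat P\to\mathbb Z^2$.

### 5.3. The group is thick

A *section* over a union of unit squares is a map $\Phi$ from its lattice points to $G$ with $\chi\circ\Phi=\mathrm{id}$. We call it $L$-Lipschitz if it sends the endpoints of each side of each square to within distance $L$. For $w\in W$, the formula

$$\phi_w(y)=w\cdot(1,\ y-\chi(w))$$

defines a uniformly Lipschitz section with image $w\mathbb Z^2$. For $p\in P$ we have $\phi_{wp}(y)=w\cdot(p,\ y-\chi(w))$. Moving the $R$-coordinate along a geodesic therefore gives the following rule.

> **Interpolation.** If $|p|_R\le CH$, then any lattice rectangle of height $H$ has a section equal to $\phi_w$ on its bottom side and to $\phi_{wp}$ on its top side. Its Lipschitz constant depends only on $C$.

**Claim.** *There is $L$ with the following property. Let $e$ be an edge of level $k$ and let $0\le i\le\max(2,2^k)$. Then the $k$-gate with lower-left corner $\operatorname{pos}(e)+(2i\,5^k,0)$ has an $L$-Lipschitz section equal to $\phi_{e^-}$ on its bottom side and to $\phi_{e^+}$ on its top side.*

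For $k=0$ all four values are prescribed. They lie uniformly close to $e^-$, because $e^+=e^-s$ and $\operatorname{pos}(e)-\chi(e^-)=z_{0,1}$.

For $k\ge1$, let $e_1,e_2$ be the legs of the triangle of type $V_{k,j,i}$ with base $e$. The two odd rows of the gate have lower-left corners $\operatorname{pos}(e_1)$ and $\operatorname{pos}(e_2)$. Fill the three $(k-1)$-gates in each by induction.

In the three solid rows, interpolate between the sections belonging to the pairs

$$(e^-,e_1^-),\qquad(e_1^+,e_2^-),\qquad(e_2^+,e^+).$$

Each pair differs by a corner element of $R$-length $O(k)$, and the rows have height $5^{k-1}$. So these sections are uniformly Lipschitz. All the pieces agree where they meet. If $L$ is large enough for the base case and for interpolation, it is preserved by the induction. This proves the claim.

Now subdivide $e_0$ repeatedly, using the $U$-triangles. After $k$ steps we obtain a path $e_{k,1},\dots,e_{k,2^k}$ from $o$ to $so$, with $\operatorname{pos}(e_{k,j})=z_{k,j}$. Fill the gates in the $j$-th odd row of $B_k$ by applying the claim to $e_{k,j}$. In the solid rows of $B_k$, interpolate between the sections belonging to

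$$(1,e_{k,1}^-),\qquad(e_{k,j}^+,e_{k,j+1}^-),\qquad(e^+_{k,2^k},s).$$

Each pair differs by a product of $O(k)$ corner elements, of total $R$-length $O(k^2)$, while the rows have height $5^k$. So $B_k$ has a uniformly Lipschitz section equal to $\phi_1$ on its bottom side and to $\phi_s$ on its top side.

Use $\phi_1$ on the lower region and $\phi_s$ on the upper region. We obtain a Lipschitz section $\Phi$ over all of $Y$. Extend it over the sides of the unit squares by geodesics, and denote the image by $\Phi(Y)$.

Since $\chi$ is Lipschitz, Lemma 7 shows that $\Phi$ is a quasi-isometric embedding and that $\Phi(Y)$ is wide. This set meets both $\mathbb Z^2$ and $s\mathbb Z^2$ in unbounded sets.

Consider the family of all flats $g\mathbb Z^2$ and all translates $g\Phi(Y)$. The flats are undistorted, again because of $\chi$. So the family is uniformly wide and covers $G$.

For a generator $x$ of $\hat P$, the flats $g\mathbb Z^2$ and $gx\mathbb Z^2$ are at uniformly bounded Hausdorff distance. The flats $g\mathbb Z^2$ and $gs\mathbb Z^2$ are linked through $g\Phi(Y)$. Since $G=\langle\hat P,s\rangle$, any two members are connected by a chain of the required kind. Hence $G$ is thick of order at most $1$.

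### 5.4. The convergence action

The corner elements can be long in $\hat P$, because of their $\mathbb Z^2$-coordinates. Apply Lemma 1 again, to embed $\hat P$ in a finitely generated group $\hat P'$ in which the corner elements at level $k$ have length $O(k+1)$. By the normal form theorem, $G$ embeds in

$$G'=W*_P\hat P'.$$

Measure lengths in $G'$. Let $\lambda_k$ be the largest value of $|s_E|$ over edge models of level $k$. The $V$-triangles give $\lambda_k\le2\lambda_{k-1}+Ck$, so $\lambda_k=O(2^k)$.

Define $\psi$ to be $0$ and $1$ at the ends of $e_0$. Proceed outwards through the tree of triangles, giving each new vertex the average of the two values already assigned in its triangle. The image of $\psi$ is dense.

Suppose that the path in $X$ from $e_0$ to $we_0$ crosses $m$ triangles. Then the jump on $we_0$ is $2^{-m}$. The $i$-th edge along this path has level at most $\min(i,m-i)$. For successive edges, the elements $e^-$ differ by a bounded product of corner elements and elements $s_E^{\pm1}$ belonging to their common triangle. Hence

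$$|w|\le C\sum_{i=0}^m2^{\min(i,m-i)}\le C2^{m/2}.$$

It follows that $|\psi(wo)-\psi(wso)|\le C(1+|w|)^{-2}$. By Lemma 2, $G'$ has uncountable Floyd boundary for $f(n)=(1+n)^{-2}$.

By Karlsson's theorem [K], $G'$ acts on this boundary as a convergence group, and the accumulation points of a subgroup are limit points of that subgroup. The subgroup $G$ contains every coset $w\hat P$ with $w\in W$. That coset accumulates at a boundary point where $\Psi=\psi(wo)$. So the limit set of $G$ is infinite, and its convergence action is non-elementary. ∎

## References

[BR] O. Baker and T. Riley, *Cannon–Thurston maps do not always exist*, Forum Math. Sigma 1 (2013), e3.

[BDM] J. Behrstock, C. Druţu and L. Mosher, *Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity*, Math. Ann. 344 (2009).

[Bo] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).

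[Bra] N. Brady, *Branched coverings of cubical complexes and subgroups of hyperbolic groups*, J. London Math. Soc. 60 (1999).

[BH] M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[Bro] K. S. Brown, *Presentations for groups acting on simply-connected complexes*, J. Pure Appl. Algebra 32 (1984).

[Ch] V. Chepoi, *Graphs of some CAT(0) complexes*, Adv. in Appl. Math. 24 (2000).

[DM] S. Das and M. Mj, *Controlled Floyd separation and non relatively hyperbolic groups*, arXiv:1408.0879.

[Du] M. J. Dunwoody, *An inaccessible group*, in Geometric Group Theory, Vol. 1, LMS Lecture Note Ser. 181, 1993.

[F] W. Floyd, *Group completions and limit sets of Kleinian groups*, Invent. Math. 57 (1980).

[G] V. Gerasimov, *Floyd maps for relatively hyperbolic groups*, Geom. Funct. Anal. 22 (2012).

[H] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London Ser. A 262 (1961).

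[K] A. Karlsson, *Free subgroups of groups with nontrivial Floyd boundary*, Comm. Algebra 31 (2003).

[L] I. Levcovitz, *Thick groups have trivial Floyd boundary*, Proc. Amer. Math. Soc. 148 (2020).

[MOY] Y. Matsuda, S. Oguni and S. Yamagata, *C∗-simplicity for groups with non-elementary convergence group actions*, arXiv:1106.2618.

[Ol] A. Yu. Olshanskii, *On subgroup distortion in finitely presented groups*, Sb. Math. 188 (1997).

[OOS] A. Yu. Olshanskii, D. Osin and M. Sapir, *Lacunary hyperbolic groups*, Geom. Topol. 13 (2009).

[Os] D. Osin, *Elementary subgroups of relatively hyperbolic groups and bounded generation*, Internat. J. Algebra Comput. 16 (2006).

[Y] W. Yang, *Peripheral structures of relatively hyperbolic groups*, arXiv:1101.2990.
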